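# Rational points of bounded height on moduli spaces of hypersurfaces and of endomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count rational points on quotients $\mathbb P(V)/\!/\mathrm{SL}_n$ over number fields, without assuming that the action is free or that semistable points are stable. As the main application, we prove Manin's conjecture, with the predicted constant, for the moduli spaces of hypersurfaces in $\mathbb P^{n-1}$ and of endomorphisms of $\mathbb P^{n-1}$, for each $n$ and all but finitely many degrees.

## Introduction

A representation $V$ of $\mathrm{SL}_n$ gives rise to a projective variety $X=\mathbb P(V)/\!/\mathrm{SL}_n$. Over a number field $F$, the invariants of $V$ define a height on $X(F)$, the *moduli height*. The conjectures of Manin [FMT], Peyre [Pe], and Batyrev and Tschinkel [BT1] predict how many rational points have bounded height. For a terminal Fano variety of Picard number one with an anticanonical height $H$, they assert that
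$$\#\{x\in X(F)\setminus Z\mid H(x)\le B\}\sim\alpha\beta\tau\cdot B$$
for a suitable thin set $Z$. Here $\alpha$, $\beta$, $\tau$ are computed from the Picard group, the Brauer group and the adelic points of the smooth locus. We refer to [Ya], Conjecture 5.6, and [LS], §2, for these formulations.

The conjectures are known for many varieties with a dense group orbit ([FMT], [BT2], [TTT]). This includes the few classical quotients which are weighted projective spaces. The Segre cubic, a quotient of $(\mathbb P^1)^6$, was treated by de la Bretèche [Br]. For quotients of projective space by finite groups, Yasuda [Ya] gave a heuristic relation with Malle's conjecture. The result closest to ours is that of Bhargava and Yang [BY], who counted $\mathrm{SL}_2(\mathbb Z)$-classes of integral binary forms of any degree by their Julia invariant.

The Julia invariant measures an integral model, and counting models is not the same as counting points of $X$. A point of small moduli height may have no semistable model at many primes, and then all its models are large. It may also have no model over $F$ at all. The aim of this paper is to control both phenomena.

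Two examples are of particular interest. For $V=\mathrm{Sym}^d(F^n)^\vee$, the quotient compactifies the moduli space of smooth hypersurfaces of degree $d$ in $\mathbb P^{n-1}$, and we put $e=\gcd(n,d)$. For $V=F^n\otimes\mathrm{Sym}^d(F^n)^\vee$, it compactifies the moduli space of endomorphisms of $\mathbb P^{n-1}$ of degree $d$ ([Si], [Le]), and we put $e=\gcd(n,d-1)$. Let $X^\circ\subset X$ be the locus of stable orbits with trivial stabilizer in $\mathrm{PGL}_n$.

**Theorem.** *For every $n\ge2$, there is a number $d_0(n)$ such that the following holds in both examples, for all $d\ge d_0(n)$ and all number fields $F$.*

i) *$X$ is a terminal Fano variety of Picard number one. There is a thin set $Z\subset X(F)$ such that, for every adelic metric on $-K_X$, with height $H$ and Tamagawa measure $\tau$,*
$$\#\{x\in X(F)\setminus Z\mid H(x)\le B\}\sim\frac{n}{\dim V}\,\tau\bigl(X^\circ(\mathbb A)^{\rm Br}\bigr)\,B .$$
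*The constant is the predicted one.*

ii) *Among these points, those represented by a hypersurface, respectively an endomorphism, with coefficients in $F$ have a positive density. It equals $1$ if and only if $e=1$.*

*Remark.* The same holds, with equidistribution, for all but finitely many irreducible representations of $\mathrm{SL}_n$. By ii), for rational maps of large odd degree, the field of moduli is a field of definition with probability strictly between $0$ and $1$, outside $Z$. The analogous question for curves of genus two is raised in [Be]. We do not make $d_0(n)$ explicit, and we prove nothing about small degrees.

We regard a rational point as a bundle decorated by a section of the bundle attached to a homogeneous representation, and use the section to bound the instability of the bundle. Over complex varieties, this is the formalism of Schmitt [Sch]. Our bundles are Hermitian, twisted by a central simple algebra, and carry fractional weights at the primes of bad reduction. The main step is a bound for the number of sections which is sharp in the height and saves a large power of the product of those primes. The description of the moduli height by minimal norms goes back to Burnol [Bu]. Averaging with local weights is as in [BS], and the fractional weights play the part of the ages in [Ya].

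### Notation

We write $\mathbb A$ for the adeles of $F$ and $|\cdot|_v$ for the normalized absolute values. At a finite place, $\mathcal O_v$ is the ring of integers, $\varpi$ a uniformizer, and $q_v$ the size of the residue field.

Let $G=\mathrm{PGL}_n$, and let $T\subset \mathrm{SL}_n$ be the diagonal torus. Weights and cocharacters of $T$ are viewed in the Euclidean space $\mathfrak a=\{\mu\in\mathbb R^n\mid\sum\mu_i=0\}$. Put
$$2\rho(\mu)=\sum_{i<k}(\mu_i-\mu_k),\qquad \delta=\binom n2 .$$
A point $t\in\mathfrak a$ is *special* if all $t_i-t_k$ are integers. We write $\{a\}$ for the fractional part of $a$. The symbol $C_n$ denotes a constant which depends only on $n$ and may change from line to line. Four quoted results are stated in the appendix.

## 1. Background and statement of the main results

### 1.1. Homogeneous representations and their weights

A representation $V$ of $\mathrm{SL}_n$ over $\mathbb Q$ is *homogeneous* if the centre acts by scalars. Let $e$ be the order of the subgroup of the centre which acts trivially. Put $m=\dim V$, and let $\ell$ be the maximal length of a weight. Weights are always counted with multiplicity.

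Let $0<\varepsilon,\theta\le\frac12$. We call a non-trivial homogeneous $V$ *$(\varepsilon,\theta)$-spread* if it has the following properties.

- **(S1)** For every unit vector $\mu\in\mathfrak a$, at least $\varepsilon m$ weights $w$ satisfy $\langle w,\mu\rangle\le-\varepsilon\ell$.
- **(S2)** For every unit vector $\mu$, a closed interval of length $\theta\ell$ contains $\langle w,\mu\rangle$ for at most $\varepsilon m/8$ weights.
- **(S3)** Let $t\in\mathfrak a$ be non-special and $c\in\mathbb R$. If $0$ lies in the convex hull of the weights with $\langle w,t\rangle\in c+\mathbb Z$, then at least $\varepsilon m$ weights satisfy $\{c-\langle w,t\rangle\}\ge\varepsilon$.

**Proposition 1.1.1.** *Let $U\ne0$ be homogeneous, and let $V_\lambda$ be irreducible of highest weight $\lambda$. There are $\varepsilon,\theta$ such that $U\otimes V_\lambda$ is $(\varepsilon,\theta)$-spread for all but finitely many $\lambda$.*

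*Proof.* Kirillov's form of the character formula says that, for small $\mu\in\mathfrak a$,
$$\frac{\operatorname{tr}(e^{i\mu}\mid V_\lambda)}{\dim V_\lambda}=\frac{\int_{\mathrm{SU}(n)}e^{i\langle\lambda+\rho,k\mu k^{-1}\rangle}dk}{\int_{\mathrm{SU}(n)}e^{i\langle\rho,k\mu k^{-1}\rangle}dk}.$$
Suppose that $|\lambda|\to\infty$, that $\lambda/|\lambda|\to\xi$, and that unit vectors $\mu$ tend to $\mu_0$. By Lévy's continuity theorem, the distribution of the numbers $\langle w,\mu\rangle/\ell$ tends to that of $k\mapsto\langle\xi,k\mu_0k^{-1}\rangle$. This function is real analytic, non-zero, and of mean zero. So the limit has no atoms and gives positive mass to the negative axis. By compactness, for large $\lambda$, (S1) holds with some $\varepsilon_1$, and for each $\varepsilon$, (S2) holds with some $\theta$.

Suppose that no $\varepsilon$ works in (S3). Then there is a sequence of counterexamples $(\lambda,t,c)$ with $|\lambda|\to\infty$ and $\varepsilon\to0$. Along it,
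$$\frac1m\Bigl|\sum_we^{2\pi i\langle w,t\rangle}\Bigr|\longrightarrow1 .$$
Let $\alpha$ be a root, and let $a$ be the distance from $\langle\alpha,t\rangle$ to $\mathbb Z$. An $\alpha$-string of length $s\ge2$ contributes a term of modulus
$$|\sin(\pi sa)/\sin(\pi a)|\le s\bigl(1-c_1\min(1,s^2a^2)\bigr),$$
with an absolute constant $c_1>0$. By (S1), at least $\varepsilon_1m$ weights lie in strings of length at least $\varepsilon_1\ell$. Hence $a=o(1/\ell)$ for every root.

Translating $t$ by a special point shifts all $\langle w,t\rangle$ by the same amount modulo $\mathbb Z$. We may therefore assume $0<|t|=o(1/\ell)$. The weights with $\langle w,t\rangle\in c+\mathbb Z$ then share a single value of $\langle w,t\rangle$. This value is $0$, by the hypothesis on the convex hull, so $c\in\mathbb Z$. By (S1), at least $\varepsilon_1m$ weights have $\langle w,t\rangle>0$. They satisfy $\{c-\langle w,t\rangle\}>\frac12$, a contradiction. ∎

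*Convention.* From now on, $V$ is $(\varepsilon,\theta)$-spread, and $m$ is sufficiently large in terms of $n,\varepsilon,\theta$. We put $j=\lceil\sqrt m\,\rceil$. Implied constants may depend on $F$, $V$ and the metric chosen below.

For $t$ in the closed fundamental alcove and $c\in\mathbb R$, let $V(t,c)$ be the sum of the weight spaces with $\{c-\langle w,t\rangle\}<\varepsilon$.

**Lemma 1.1.2.** *There are a quotient $V'$ of $\mathrm{Sym}^jV$ and a non-zero equivariant polynomial map $\Phi\colon V\to V'$, homogeneous of degree $j$, which vanishes on every $V(t,c)$ of codimension at least $\varepsilon m$.*

*Proof.* The root strings through a longest weight show that $\ell\le C_nm$. For $0\le c<1$, the subspace $V(t,c)$ is constant on the faces of an arrangement of at most $m^{C_n}$ hyperplanes in $\mathfrak a\times\mathbb R$. So there are at most $m^{C_n}$ such subspaces.

Fix one of codimension at least $\varepsilon m$. For a form $f$ of degree $j$, the function $f(gu)$ on $\mathrm{SL}_n\times V(t,c)$ is a polynomial of degree at most $C_nj\ell$ in $g$ and a form of degree $j$ in $u$. The number of linear conditions on $f$ imposed by its vanishing is therefore at most
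$$m^{C_n}\dim\mathrm{Sym}^jV(t,c)\le m^{C_n}(1-\varepsilon/2)^j\dim\mathrm{Sym}^jV .$$
For large $m$, the forms satisfying all these conditions make up a non-zero subrepresentation. Let $V'$ be its dual, and let $\Phi$ be the evaluation map. ∎

We fix $\mathrm{SL}_n$-stable $\mathbb Z$-lattices in $V$ and $V'$ for which $\Phi$ is integral.

### 1.2. The quotient and its twists

Let $\mathbb P$ be the space of lines in $V$, and let $\pi\colon\mathbb P^{\rm ss}\to X$ be the quotient map. Let $\mathbb P^\circ$ be the set of stable points with trivial stabilizer in $G$.

By the Hilbert–Mumford criterion and (S1), a non-stable point can be moved into a sum of weight spaces of codimension at least $\varepsilon m$. By (S3), the same is true of a stable point fixed by $e^{2\pi it}$ with $t$ non-special. So $\mathbb P\setminus\mathbb P^\circ$ has codimension at least $\varepsilon m-n^2\ge2$.

The map $\mathbb P^\circ=\pi^{-1}(X^\circ)\to X^\circ$ is a $G$-torsor. The ring of invariants is factorial, so $X\setminus X^\circ$ contains no divisor. An invariant volume form on $G$ identifies $\pi^*(-K_{X^\circ})$ with $\mathcal O(m)$. Thus $-K_X$ is ample, and $X$ has Picard number one.

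The torsor defines an Azumaya algebra $\mathcal A$ on $X^\circ$. We call a central simple algebra $A$ of degree $n$ over a field $K\supset F$ *admissible* if $e[A]=0$. Its class in $H^1(K,G)$ then lifts to a cocycle in $\mathrm{SL}_n/\mu_e$, which becomes trivial over every field splitting $A$. Twisting by this cocycle gives $K$-forms $V_A$, $\mathbb P_A$ and $G_A=A^\times/\mathbb G_m$. The invariants remain defined over $K$ on $V_A$.

For $x\in X^\circ(K)$, the twist of $\mathbb P$ by $\mathcal A(x)$ has a rational point, which forces $\mathcal A(x)$ to be admissible. Hence
$$X^\circ(K)=\bigsqcup_{A\text{ admissible}}\mathbb P_A^\circ(K)/G_A(K),\tag{1}$$
and every term is non-empty.

We have $\operatorname{Pic}X^\circ=\frac ne\mathbb Z\subset\operatorname{Pic}\mathbb P^\circ$. Sansuc's exact sequence ([Sa], Proposition 6.10) reads
$$\operatorname{Pic}X^\circ\to\operatorname{Pic}\mathbb P^\circ\to\operatorname{Pic}G=\mathbb Z/n\to\operatorname{Br}X^\circ\to\operatorname{Br}\mathbb P^\circ=\operatorname{Br}F .$$
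So $\operatorname{Br}X^\circ/\operatorname{Br}F$ has order $e$. By (1) at a finite place, it is generated by $\mathcal A$. Thus
$$\alpha=\frac n{em},\qquad\beta=e.\tag{2}$$
By global class field theory, $X^\circ(\mathbb A)^{\rm Br}$ is the disjoint union, over the admissible $F$-algebras $A$, of the sets
$$X^\circ(\mathbb A)_A=\{(x_v)\mid\mathcal A(x_v)\cong A_v\text{ for all }v\}.$$

#### Heights and measures

Choose integral invariants $f_0,\dots,f_s$ of a common degree $d_1$ which cut out the null cone. An adelic metric on $-K_X$ is given by continuous functions $\nu_v$ on $X(F_v)$, almost all zero. For $u\in V_A$ above $x$, we put
$$|u|_v^{\rm inv}=\exp(\nu_v(x))\max_i|f_i(u)|_v^{1/d_1},\qquad H(x)=\prod_v\bigl(|u|_v^{\rm inv}\bigr)^m .$$
The metric defines local measures $\tau_v$ as in [Pe]. On $X^\circ(\mathbb A)$, we use the measure
$$\tau=\frac{\operatorname{Res}_{s=1}\zeta_F(s)}{|\operatorname{disc}F|^{\dim X/2}}\prod_{v\mid\infty}\tau_v\prod_{v\nmid\infty}(1-q_v^{-1})\tau_v .$$

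We fix a finite set $S$ of places, containing the infinite ones and those with $\nu_v\ne0$, such that:

- the ring $\mathcal O_S$ of $S$-integers is principal;
- the map $\pi$ and the torsor $\pi^{-1}(X^\circ)\to X^\circ$ extend over $\mathcal O_S$;
- for $v\notin S$, the $f_i$ cut out the null cone modulo $v$, and the residue characteristic is large in terms of $V$.

### 1.3. Frames

A *frame* at $v$ is a coset $b$ of an element $g\in\mathrm{SL}_n(\bar F_v)$ modulo $\mathrm{SL}_n(\bar{\mathcal O}_v)$, or modulo $\mathrm{SU}(n)$ if $v$ is infinite. On every representation, it defines a norm $\|u\|_b=\|g^{-1}u\|$. Here $\|\cdot\|$ is the norm of the chosen lattice, or a fixed $\mathrm{SU}(n)$-invariant Hermitian norm, squared if $v$ is complex. For $y=[u]$, we set
$$\psi_v(y,b)=\log\bigl(\|u\|_b/|u|^{\rm inv}_v\bigr).$$
This function is $G$-invariant. It is non-negative for $v\notin S$.

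Let $A$ be admissible over $F_v$. A frame is *rational* if it is fixed by the twisted Galois action. For infinite $v$, choose a rational frame $b_v^0$, and let $K_v\subset G_A(F_v)$ be its stabilizer.

For finite $v$, we use the following description of buildings [BrT]. The algebra $A$ splits over the maximal unramified extension $L$ of $F_v$. The points with rational coordinates in the building $\mathcal B$ of $\mathrm{SL}_n(L)$ are the frames $g\varpi^t$, with $g\in\mathrm{SL}_n(L)$ and $t$ rational in the closed fundamental alcove. For these,
$$\|u\|_{g\varpi^t}=\max_w\|(g^{-1}u)_w\|\,q_v^{\langle w,t\rangle}.\tag{3}$$
The frame is *special* if $t$ is. The Galois fixed points of $\mathcal B$ form the building $\mathcal B_A$ of $G_A(F_v)$. It contains special frames only if $A$ is split, and then they form a single orbit under $G_A(F_v)$.

A maximal order of $A$ determines a vertex $b_v^0$ of $\mathcal B_A$. Let $K_v$ be the image of its group of units in $G_A(F_v)$. Fix a closed chamber $\Delta_v\ni b_v^0$ of $\mathcal B_A$. It meets every orbit, and it is fixed pointwise by a subgroup of index at most $q_v^{n^2}$ in $K_v$.

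**Proposition 1.3.1.** i) *There is a constant $C_0$ such that, for $v\in S$ and $y\in\mathbb P_A^\circ(F_v)$, one has $\psi_v(y,gb_v^0)\le C_0$ for some $g\in G_A(F_v)$.*

ii) *For $v\notin S$, there is a set $\Theta_v\subset\Delta_v$ of at most $q_v$ frames such that every $y\in\mathbb P^\circ_A(F_v)$ satisfies $\psi_v(y,gb)=0$ for some $b\in\Theta_v$ and $g\in G_A(F_v)$. We may assume that $\Theta_v$ contains $b^0_v$ and no other special frame.*

For hypersurfaces in residue characteristic zero, compare ii) with [SW], Theorem 1.7.

*Proof.* i) There are only finitely many pairs $(v,A)$. If the claim fails, there are points $y_k$ with $\psi_v(y_k,b^0_v)\to\infty$, each within $1$ of the infimum on its orbit. A limit point $[u]$ lies in the null cone. By Theorem 3.1, some $g\in\mathrm{SL}_1(A)(F_v)$ decreases $\log\|u\|_{b_v^0}$ by more than $2$. It does the same for nearby $y_k$, a contradiction.

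ii) Write $y=[u]$ and $\Psi(b)=\log_{q_v}\|u\|_b$. By (3), on each apartment, $\Psi$ is a maximum of functions $\langle w,t\rangle+c_w$ with $c_w\in\mathbb Z$. It is proper there, because $y$ is stable. So it attains its minimum on the apartment at a point where $t$ and $\Psi$ have denominators dividing a number $M=M(V)$. Since $\Psi$ is bounded below, it has a global minimum at such a point, which we may take to be $b=\varpi^t$.

Let $\bar u\ne0$ be the reduction of $\varpi^{\Psi(b)}\cdot\varpi^{-t}u$. Its weights satisfy $\langle w,t\rangle\in\Psi(b)+\mathbb Z$. Hence $\bar u$ is an eigenvector of $\sigma=\operatorname{diag}(\zeta^{Mt_i})$, where $\zeta$ is a primitive $M$-th root of unity in the residue field.

Suppose that $\bar u$ lies in the null cone. By Theorem 3.1, $\sigma$ lies in the parabolic subgroup attached to $\bar u$. A maximal torus $T'$ of that subgroup through $\sigma$ contains a cocharacter driving $\bar u$ to $0$. We have $T'=\bar zT\bar z^{-1}$ with $\bar z$ in the centralizer of $\sigma$. Lift $\bar z$ to $z\in\mathrm{SL}_n(\mathcal O_L)$ with $z_{ik}=0$ unless $t_i-t_k\in\mathbb Z$. Then $g=\varpi^tz\varpi^{-t}$ lies in $\mathrm{SL}_n(L)$ and fixes $b$. In the apartment of $g$, the weights at which the maximum (3) is attained lie in an open half space. So $\Psi$ decreases in some direction, a contradiction. Therefore, some $f_i(\bar u)$ is non-zero, that is, $\psi_v(y,b)=0$.

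The function $\Psi$ is convex and Galois invariant on $\mathcal B$. The circumcentre of the finite Galois orbit of $b$ is thus a minimum point in $\mathcal B_A$. After moving $y$, it lies in $\Delta_v$. This is a simplex in an apartment of $\mathcal B$, and its vertices are barycentres of facets. So $\Psi$ attains its minimum on $\Delta_v$ at a point whose denominators are bounded in terms of $V$. There are $O(1)$ such points, and the special ones are all conjugate to $b_v^0$. ∎

**Lemma 1.3.2.** *Let $v\notin S$, let $b\in\mathcal B_A$ be a non-special frame, and let $u\in V_A$ satisfy $\psi_v([u],b)=0$. Put $r=\|u\|_b$. Let $\Lambda\supset\Lambda'$ be the balls in $V_A$ of radii $r$ and $rq_v^{-\varepsilon}$. Then*
$$\dim\Lambda'/\varpi\Lambda\ge\varepsilon m\qquad\text{and}\qquad\|\Phi(u)\|_b\le q_v^{-\varepsilon}r^j .$$

*Proof.* Galois stable lattices descend along unramified extensions. So we may work over $L$ and assume $b=\varpi^t$. Write $r=q_v^c$. By (3), $\Lambda$ has a basis of weight vectors with norms $rq_v^{-\{c-\langle w,t\rangle\}}$. Some invariant is non-zero on the reduction of $u$, so the hypothesis of (S3) holds. This gives the first inequality.

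It also shows that $V(t,c)$ has codimension at least $\varepsilon m$, so $\Phi$ vanishes on it. The vector $u$ differs from an element of $V(t,c)\cap\Lambda$ by an element of $\Lambda'$. The second inequality follows from the integrality of $\Phi$. ∎

### 1.4. Adelic frames and their slopes

Let $A=M_r(D)$ be admissible over $F$, with $D$ a division algebra. We take the frames $b_v^0$ attached to $M_r(\mathcal O_D)$, for a maximal order $\mathcal O_D$. At infinite places, we take those attached to the conjugate transpose for a positive involution of $D_v$.

An *adelic frame* is a family $\mathbf b=(b_v)$ of rational frames with $b_v\in\mathcal B_{A_v}$ for finite $v$ and $b_v=b_v^0$ for almost all $v$. A place $v\notin S$ is *bad* if $b_v$ is not special. The *level* of $\mathbf b$ is
$$N=\prod_{v\text{ bad}}q_v .$$

Using the twisted Galois action, we transport the norms to all places of $\bar F$. This makes sense on every representation, since the centre of $\mathrm{SL}_n$ acts by isometries. We obtain logarithmic heights $h_{\mathbf b}$, normalized so that $h_{\mathbf b}(u)=\sum_v\log\|u\|_{b_v}$ for $u\in V_A$. The *degree* of a subspace is minus the height of its determinant.

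The space $\bar F^n$, with these norms, comes from a Hermitian bundle of degree zero over a finite extension of $F$. Let
$$\mu(\mathbf b)=(\mu_1\ge\dots\ge\mu_n)\in\mathfrak a$$
be its Harder–Narasimhan slopes. By uniqueness, the Harder–Narasimhan flag is fixed by the twisted Galois action.

**Proposition 1.4.1.** *Let $\mu=\mu(\mathbf b)$. There is $\gamma\in\mathrm{SL}_n(\bar F)$ with the following properties, the constants being independent of $A$ and $\mathbf b$.*

i) *Let $u$ be a vector in a fixed representation. If $\gamma^{-1}u$ has a non-zero component of weight $w$, then $h_{\mathbf b}(u)\ge-\langle w,\mu\rangle-O(1)$.*

ii) *If $\mu_i-\mu_{i+1}$ is sufficiently large, the first $i$ columns of $\gamma$ span a member of the Harder–Narasimhan flag.*

*Proof.* By Theorem 3.2, there is a basis $e_1,\dots,e_n$ of determinant $1$, ordered by increasing height, with $\sum h_{\mathbf b}(e_i)\le c$. Let $\gamma$ have these columns.

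One of $e_1,\dots,e_i$ lies outside the part of the flag with slopes $>\mu_i$. Hence $h_{\mathbf b}(e_i)\ge-\mu_i$. Since $\sum\mu_i=0$, it follows that $h_{\mathbf b}(e_i)\le-\mu_i+c$. A vector of height $<-\mu_{i+1}$ lies in the part with slopes $>\mu_{i+1}$. This proves ii).

Consider a place of a field of definition, with frame represented by $g$. Put $a=\sum\log\|g^{-1}e_i\|\ge0$. The weighted sum of these numbers over all places is at most $c$. Choose $s\in T$ with $|s_i|=\|g^{-1}e_i\|\exp(-a/n)$. The matrix $g^{-1}\gamma s^{-1}$ has determinant $1$ and columns of norm $\exp(a/n)$. Therefore,
$$\log\|g^{-1}u\|\ge\log|w(s)|+\log\|(\gamma^{-1}u)_w\|-O(a),$$
with an additional term $O(1)$ at infinite places. Summing over all places gives i). ∎

### 1.5. A weight inequality

For dominant $\mu\in\mathfrak a$ and $h\ge0$, put
$$W(\mu,h)=\bigoplus_{h+\langle w,\mu\rangle\ge0}V_w,\qquad E(\mu,h)=\sum_w\max\bigl(0,-h-\langle w,\mu\rangle\bigr).$$
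Let $P_\mu$ be the parabolic subgroup whose roots are the $\alpha$ with $\langle\alpha,\mu\rangle\ge0$. It preserves $W(\mu,h)$. We call $(\mu,h)$ *covering* if the map
$$\Gamma\colon\mathrm{SL}_n\times^{P_\mu}W(\mu,h)\longrightarrow V$$
is dominant. The tangent space argument in the next proof is that of Belkale and Kumar [BK] and Ressayre [Re].

**Proposition 1.5.1.** *Let $(\mu,h)$ be covering.*

i) *$W(\mu,h)$ has codimension at most $\delta$, and $E(\mu,h)\le2\rho(\mu)$.*

ii) *If $E(\mu,h)=2\rho(\mu)$ and $\mu\ne0$, then $\Gamma$ is generically finite of degree at least $2$.*

*Proof.* Write $W=W(\mu,h)$. By generic smoothness, the map
$$\mathfrak{sl}_n/\mathfrak p_\mu\to V/W,\qquad \xi\mapsto\xi u,$$
is surjective for general $u\in W$. The rows of its matrix are indexed by the weights $w$ of $V/W$. The columns are indexed by the roots $-\alpha$ with $\langle\alpha,\mu\rangle>0$. The corresponding entry is linear in $u_{w+\alpha}$, so it vanishes unless $h+\langle w+\alpha,\mu\rangle\ge0$. A non-zero maximal minor gives an injection $w\mapsto\alpha(w)$ with
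$$-h-\langle w,\mu\rangle\le\langle\alpha(w),\mu\rangle .$$
This proves i).

In the case of equality, every column is used. So the matrix is square, and $\Gamma$ is generically finite. Give the coordinates of $V_w\subset W$ the degree $h+\langle w,\mu\rangle\ge0$. The determinant $J$ of the matrix has degree $2\rho(\mu)-E(\mu,h)=0$. Hence all its factors have degree $0$.

Suppose that $\Gamma$ is birational. Then it is an open immersion on $\mathrm{SL}_n\times^{P_\mu}\{J\ne0\}$. Let $\lambda$ be the sum of the roots which are positive on $\mu$. The inverse of $\Gamma$ gives a rational map
$$V\dashrightarrow\mathrm{SL}_n/P_\mu\subset\mathbb P(V_\lambda).$$
Represent it by coprime forms of degree $k\ge0$. The resulting map $Q\colon V\to V_\lambda$ is equivariant, because $\mathrm{SL}_n$ has no characters.

On $W$, the map $Q$ is a non-zero polynomial $f$ times a highest weight vector. Since $Q$ vanishes on no divisor, $f$ has no zeros on $\{J\ne0\}$. So every irreducible factor of $f$ divides $J$, and $f$ has degree $0$ in our grading. By $T$-equivariance, however, its degree is $kh+\langle\lambda,\mu\rangle>0$. ∎

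#### The exceptional set

Only finitely many pairs $(P_\mu,W(\mu,h))$ occur. If $\Gamma$ is generically finite of degree at least $2$, its projectivization descends along the torsor to a map $Y\to X^\circ$ of the same degree, with $Y$ geometrically integral. Let $Z_0\subset X(F)$ consist of:

- the points outside $X^\circ$;
- the points in the image of $\{\Phi=0\}$;
- the points in the image of the closure of $\mathrm{SL}_n\cdot W(\mu,h)$, for $(\mu,h)$ not covering;
- the images of the sets $Y(F)$.

This set is thin, and it does not depend on the metric.

*Example 1.5.2.* For binary forms of degree $d$, take $\mu=(1,-1)$ and $h=d-2$. Then $E(\mu,h)=2\rho(\mu)=2$, and $Y$ parameterizes forms with a marked root. So the forms with a rational root lie over $Z_0$.

### 1.6. The main results

#### The first main result

Put $\kappa=\varepsilon^3\theta m/(32j)$. This number tends to infinity with $m$.

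**Theorem 1.6.1.** *There is $\eta\in(0,1]$ with the following property. Let $A$ be admissible over $F$, let $\mathbf b$ be an adelic frame with slopes $\mu$ and level $N$, and let $h\in\mathbb R$. The number of $y\in\mathbb P^\circ_A(F)$ with*
$$\pi(y)\notin Z_0,\qquad h_{\mathbf b}(y)\le h,\qquad\psi_v(y,b_v)=0\ \text{ for all }v\notin S$$
*is*
$$\ll N^{1-\kappa}\exp\bigl(mh+2\rho(\mu)-\eta|\mu|\bigr),$$
*uniformly in $A$, $\mathbf b$ and $h$.*

#### The second main result

**Theorem 1.6.2.** *Let $Z\supset Z_0$ be thin. Let $\Xi$ be a bounded continuous function on $X^\circ(\mathbb A)$ which depends on finitely many coordinates.*

i) *The set $X^\circ(\mathbb A)^{\rm Br}$ has finite volume, and*
$$\lim_{B\to\infty}\frac1B\sum_{\substack{x\in X(F)\setminus Z\\H(x)\le B}}\Xi(x)=\frac nm\int_{X^\circ(\mathbb A)^{\rm Br}}\Xi\,d\tau .$$

ii) *For every admissible $A$, the formula remains true if the sum is restricted to $\mathcal A(x)\cong A$ and the integral to $X^\circ(\mathbb A)_A$.*

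## 2. The proofs

### 2.1. Proof of Theorem 1.6.1

Let $\mathcal Y$ be the set to be counted. We may assume that it is non-empty. By Proposition 1.4.1, after increasing $h$ by a constant and keeping $\mathcal Y$ unchanged, all its points lie in $\gamma W(\mu,h)$. They are semistable, so $h\ge0$. By the definition of $Z_0$, the pair $(\mu,h)$ is covering.

Let $a_1\le\dots\le a_m$ be the numbers $h+\langle w,\mu\rangle$. Their sum is $mh$. By Proposition 1.5.1,
$$a_{\delta+1}\ge0.\tag{4}$$

#### The strict weight inequality

We claim that, for some $\eta\in(0,1]$,
$$E(\mu,h)\le2\rho(\mu)-\eta|\mu|+O(1).\tag{5}$$
Otherwise, there is a sequence of data $(A_k,\mathbf b_k,h_k,\gamma_k,y_k)$ as above whose slopes $\mu^k$ satisfy
$$E(\mu^k,h_k)>2\rho(\mu^k)-|\mu^k|/k+k .$$
Proposition 1.5.1 i) gives $|\mu^k|>k^2$. Since $2\rho(\mu^k)\ge|\mu^k|$, we also have $E(\mu^k,h_k)>0$, so that $h_k<\ell|\mu^k|$.

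Pass to a subsequence along which $(\mu^k,h_k)/|\mu^k|$ tends to a limit $(\mu',h')$. For large $k$, we have $W(\mu^k,h_k)\subset W(\mu',h')$. Thus $(\mu',h')$ is covering, and $E(\mu',h')\ge2\rho(\mu')$. By Proposition 1.5.1 ii), this pair defines one of the covers $Y$.

The gaps of $\mu^k$ at the positions which define $P_{\mu'}$ tend to infinity. By Proposition 1.4.1 ii), the flag $\gamma_kP_{\mu'}$ is fixed by the twisted Galois action for large $k$. The pair $(\gamma_kP_{\mu'},y_k)$ then gives a point of $Y(F)$ above $\pi(y_k)$. This contradicts $\pi(y_k)\notin Z_0$.

#### A bound for the level

By (S1), more than $\delta$ of the $a_i$ are at most $h-\varepsilon\ell|\mu|$. So (4) gives $\ell|\mu|\le h/\varepsilon$.

Let $[u]\in\mathcal Y$. Then $\Phi(u)\ne0$, and the weights of $V'$ have length at most $j\ell$. Proposition 1.4.1 and Lemma 1.3.2 yield
$$-j\ell|\mu|-O(1)\le h_{\mathbf b}(\Phi(u))\le jh-\varepsilon\log N+O(1).$$
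Hence
$$\log N\le2jh/\varepsilon^2+O(1).\tag{6}$$

We may assume $\delta\le\varepsilon m/8$. For $i>\varepsilon m/4$, property (S2) and (4) give $a_i\ge\theta\ell|\mu|$. Since also $a_i\ge h-\ell|\mu|$, we get $a_i\ge\theta h/2$. For every integer $c$ with $\varepsilon m/2<c\le m$, it follows from (6) that
$$\sum_{i\le c}a_i\ge-E(\mu,h)+\frac{\varepsilon\theta m}{16}h\ge-E(\mu,h)+\kappa\log N-O(1).\tag{7}$$

#### Counting in a box

Let $v\notin S$. The norms of the non-zero vectors of $V_A\otimes F_v$ lie in one coset of $q_v^{\mathbb Z}$ if $v$ is not bad. They lie in at most $m\le q_v$ cosets if $v$ is bad. Divide $\mathcal Y$ accordingly into at most $N$ classes, and fix a non-empty class.

Choose representatives $r_v$ of its cosets, almost all equal to $1$. Since $\mathcal O_S$ is principal, each point of the class has a representative $u$ with $\|u\|_{b_v}=r_v$ for all $v\notin S$. By Dirichlet's unit theorem, we may also arrange $\|u\|_{b_v}\le r_v$ for $v\in S$, where these radii are independent of $u$ and $\prod_vr_v\asymp\exp(h)$.

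Let $W\subset V_A$ be the span of these vectors, and let $c$ be its codimension. Consider the box in $W\otimes\mathbb A$ defined by $\|u\|_{b_v}\le r_v$ for all $v$. Normalize the Haar measure so that $W$ has covolume $1$.

The number of points of $W$ in the box is $\ll$ its volume. Indeed, choose a basis $(u_i)$ of $W$ in the box, and a fixed bounded fundamental domain $\mathcal F$ for $\mathbb A/F$ which is integral at the finite places. The translates of $\sum\mathcal Fu_i$ by those points are disjoint and have volume $1$. They lie in the box enlarged by a constant factor at the infinite places.

To estimate the volume, choose at each place a basis of the local ball: an $\mathcal O_v$-basis if $v$ is finite, and an orthogonal basis of vectors of norm $r_v$ otherwise. Let $\omega_v$ be its exterior product. The volume of the box is
$$\asymp\exp(\deg W)\prod_v\|\omega_v\|_{b_v}.$$
Hadamard's inequality gives $\|\omega_v\|_{b_v}\le r_v^{m-c}$.

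At a bad place, the image of $\Lambda\cap(W\otimes F_v)$ in $\Lambda/\varpi\Lambda$ has codimension $c$. By Lemma 1.3.2, the basis can be chosen with at least $\varepsilon m-c$ vectors in $\Lambda'$. Furthermore, Proposition 1.4.1 for $\bigwedge^{m-c}V$ gives
$$(m-c)h+\deg W\le\sum_{i>c}a_i+O(1).$$
Altogether, the number of points in the class is
$$\ll\exp\Bigl(mh-\sum_{i\le c}a_i\Bigr)\,N^{-\varepsilon\max(0,\,\varepsilon m-c)} .$$

If $c\le\varepsilon m/2$, we use $\sum_{i\le c}a_i\ge-E(\mu,h)$ and $\varepsilon^2m/2\ge\kappa$. If $c>\varepsilon m/2$, we use (7). In both cases, the bound is $\ll N^{-\kappa}\exp(mh+E(\mu,h))$. Summing over the classes and applying (5) completes the proof. ∎

### 2.2. Proof of Theorem 1.6.2

Put $\Theta_v=\{b_v^0\}$ for $v\in S$. A *type* is a pair $(A,\mathbf b)$ consisting of an admissible $F$-algebra and an adelic frame with $b_v\in\Theta_v$ for all $v$. Every place outside $S$ at which $A$ ramifies is bad. Hence there are $O(N^2)$ types with a given set of bad places.

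Write $[G_A]=G_A(F)\backslash G_A(\mathbb A)$. Let $dg=\prod dg_v$ be the Tamagawa measure, defined by the twist of the volume form on $G$. Let $d^0g$ be the measure obtained from it by giving $K_v$ volume $1$ at all finite places.

#### A mass estimate

**Lemma 2.2.1.** *For every type of level $N$,*
$$\int_{[G_A]}\exp\bigl(2\rho(\mu(g\mathbf b))-\eta|\mu(g\mathbf b)|\bigr)\,d^0g\ll N^{C_n}.$$

*Proof.* Let $P=MU$ be the stabilizer of a standard flag of $D$-subspaces in $D^r$. It corresponds to a flag in $\bar F^n$. Let $H_P(g)\in\mathfrak a$ be the vector of slopes of its graded pieces with respect to $g\mathbf b^0$.

The $r$ diagonal idempotents of $A$ split $\bar F^n$ into blocks. These are orthogonal for $\mathbf b^0$ and are permuted by isometries, so they have degree zero. Thus $H_P(1)=0$, and $H_P$ is the usual Iwasawa coordinate. It takes values in the space $\mathfrak a_P$ of vectors which are constant on the blocks of $P$. The modulus character of $P(\mathbb A)$ is $\exp(2\rho(H_P))$.

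After multiplying $g$ by an element of $G_A(F)$, the Harder–Narasimhan flag of $g\mathbf b$ is standard, say with stabilizer $P$. The frames $b_v$ and $b_v^0$ lie in one chamber, and they agree unless $v$ is bad. Therefore,
$$|\mu(g\mathbf b)-H_P(g)|\le C_n\log N .$$
So the integral is at most
$$N^{C_n}\sum_P\int_{P(F)\backslash G_A(\mathbb A)}\exp\bigl(2\rho(H_P(g))-\eta|H_P(g)|\bigr)\,d^0g .$$
By the Iwasawa decomposition, the term belonging to $P$ is
$$\ll\operatorname{vol}\bigl(U(F)\backslash U(\mathbb A)\bigr)\operatorname{vol}\bigl(M(F)\backslash M(\mathbb A)^1\bigr)\int_{\mathfrak a_P}\exp(-\eta|\xi|)\,d\xi .$$
Here the intersections with $K_v$ have volume $1$ at the finite places. The implied constant is uniform, because only finitely many situations occur at the infinite places.

The group $U$ is an iterated extension of at most $n^2$ copies of $D$. The group $M$ is a product of groups $\mathrm{GL}_{r_i}(D)$ modulo $\mathbb G_m$. By Theorem 3.4, both volumes are $\ll N^{C_n}$. ∎

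#### Local weights

For $v\notin S$, order $\Theta_v$, beginning with $b^0_v$. The *type* of a point $x\in\pi(\mathbb P_A^\circ(F_v))$ is the first $b$ such that $\psi_v(y,b)=0$ for some $y\in\mathbb P_A^\circ(F_v)$ above $x$. It exists by Proposition 1.3.1. The set $\{\psi_v(\cdot,b)=0\}$ is compact and open in $\mathbb P_A^{\rm ss}(F_v)$, so the type is a locally constant function of $x$. Let $\chi_b$ be the characteristic function of
$$\{y\in\mathbb P^\circ_A(F_v)\mid\psi_v(y,b)=0\text{ and }\pi(y)\text{ has type }b\}.$$

For $v\in S$, every point has type $b=b_v^0$. We put $\chi_b(y)=\chi(\psi_v(y,b))$, where $\chi\colon\mathbb R\to[0,1]$ is continuous, equals $1$ up to $C_0+1$, and vanishes beyond $C_0+2$.

In both cases, define
$$\varphi_b(y)=\chi_b(y)\Big/\int_{G_A(F_v)}\chi_b(g^{-1}y)\,dg_v ,$$
with $\varphi_b=0$ where $\chi_b=0$. The action on $\mathbb P^\circ$ is proper, so $\varphi_b$ is continuous on $\mathbb P^\circ_A(F_v)$. It has the following properties.

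- For $v\in S$, we have $\varphi_b\ll1$. Indeed, by Proposition 1.3.1 i), the integrand equals $1$ on a translate of a fixed neighbourhood of the identity.
- For $v\notin S$, the denominator is at least the volume of the stabilizer of $b$. So $\varphi_b\le q_v^{n^2}/\operatorname{vol}K_v$, and $\varphi_b\le1/\operatorname{vol}K_v$ if $b$ is special.
- Let $v\notin S$, let $A_v$ be split, and let $y\in\mathbb P^\circ(\mathcal O_v)$. Then $\varphi_{b_v^0}(y)=1/\operatorname{vol}K_v$. Indeed, every point above $\pi(y)$ with semistable reduction is an $\mathcal O_v$-point of the same fibre of the torsor.

#### Unfolding

Every $x\in X^\circ(F)$ has a type $(A,\mathbf b)$, with $A=\mathcal A(x)$. Put $\varphi_{\mathbf b}=\prod_v\varphi_{b_v}$. For $y\in\mathbb P_A^\circ(F)$, the integral of $\varphi_{\mathbf b}(g^{-1}y)$ over $G_A(\mathbb A)$ is $1$ if $\pi(y)$ has type $(A,\mathbf b)$, and $0$ otherwise. By (1),
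$$\sum_{\substack{x\in X(F)\setminus Z\\H(x)\le B}}\Xi(x)=\sum_{(A,\mathbf b)}\int_{[G_A]}R_{A,\mathbf b}(g,B)\,dg,\tag{8}$$
where
$$R_{A,\mathbf b}(g,B)=\sum_{\substack{y\in\mathbb P_A^\circ(F),\ \pi(y)\notin Z\\H(\pi(y))\le B}}\varphi_{\mathbf b}(g^{-1}y)\,\Xi(\pi(y)).$$

If $y$ contributes to this sum, then $\psi_v(y,g_vb_v)=0$ for $v\notin S$, and
$$h_{g\mathbf b}(y)=\frac1m\log H(\pi(y))+\sum_{v\in S}\psi_v(y,g_vb_v)\le\frac1m\log B+O(1).$$
Theorem 1.6.1 gives, uniformly in $B$,
$$B^{-1}|R_{A,\mathbf b}(g,B)|\,dg\ll N^{n^2+1-\kappa}\exp\bigl(2\rho(\mu(g\mathbf b))-\eta|\mu(g\mathbf b)|\bigr)\,d^0g .$$
Integrate the right hand side and sum over all types. By Lemma 2.2.1, the result is $\ll\sum N^{C_n-\kappa}$, the sum running over all finite sets of bad places. It converges, since we may assume $\kappa\ge C_n+2$. So we may apply dominated convergence to (8), divided by $B$.

#### The limit

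Fix $A$, $\mathbf b$ and $g$. On the support of $\varphi_{\mathbf b}(g^{-1}y)$, the function $H\circ\pi$ is the anticanonical height of a continuous adelic metric on the projective space $\mathbb P_A$. To obtain this metric, use the norms $\|\cdot\|_{g_vb_v}$, multiplied for $v\in S$ by $\exp(-\min(\psi_v,C_0+2))$. The preimage of $Z$ in $\mathbb P_A^\circ(F)$ is thin, because $\pi$ has geometrically integral fibres there.

Let $S'\supset S$ be a large finite set of places. If $y$ is an integral point of $\mathbb P_A^\circ$ outside $S'$, its local weights outside $S'$ are the constants $1/\operatorname{vol}K_v$. Their product converges. The remaining factor is bounded, and it is continuous outside a closed null set. By Theorem 3.3, the contribution of these points to $B^{-1}R_{A,\mathbf b}(g,B)$ tends to $1/m$ times the corresponding integral over $\mathbb P_A(\mathbb A)$.

We evaluate this integral along the fibres of $\pi$. On the support of the integrand, the local measure on $\mathbb P_A^\circ(F_v)$ is composed of $dg_v$ and $\tau_v$. Each weight has integral $1$ on the fibres of its type. The result is therefore the integral of $\Xi$ over the adelic points of type $(A,\mathbf b)$ which are integral outside $S'$.

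The weights are bounded. By Theorem 3.3 again, the upper limit of the contribution of the other points tends to zero as $S'$ grows. Thus
$$\lim_{B\to\infty}B^{-1}R_{A,\mathbf b}(g,B)=\frac1m\int_{X^\circ(\mathbb A)_{A,\mathbf b}}\Xi\,d\tau ,$$
where $X^\circ(\mathbb A)_{A,\mathbf b}$ is the set of adelic points of type $(A,\mathbf b)$.

This limit is independent of $g$, and $[G_A]$ has volume $n$ by Theorem 3.4. Summing over $\mathbf b$ gives ii). Summing also over $A$ gives the formula in i). For $\Xi=1$, the convergence of the sum shows that the volume is finite. ∎

### 2.3. Proof of the theorem in the introduction

Apply Proposition 1.1.1 with $U$ the trivial or the standard representation. For $d\ge d_0(n)$, our convention on $V$ is then satisfied. The asymptotic formula is Theorem 1.6.2 i) with $\Xi=1$.

We show next that $X$ is terminal. At a finite place, $\mathcal A$ takes every admissible value on a set of positive measure. So the finiteness of $\tau(X^\circ(\mathbb A)^{\rm Br})$ implies that of $\tau(X^\circ(\mathbb A))$. Hence
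$$\sum_{v\notin S}\tau_v\bigl(X^\circ(F_v)\setminus X^\circ(\mathcal O_v)\bigr)<\infty.\tag{9}$$

Choose a resolution of $X$ which is an isomorphism over the smooth locus and whose exceptional locus is a divisor. Suppose that some exceptional prime divisor has discrepancy $\le0$. Let $v$ be a large place which splits completely in a suitable finite extension of $F$. By the Lang–Weil estimates, this divisor has $\gg q_v^{\dim X-1}$ points modulo $v$ outside the other exceptional divisors. Each of their residue discs has measure at least $q_v^{-\dim X}$ and is disjoint from $X^\circ(\mathcal O_v)$. By Chebotarev's theorem, this contradicts (9).

Thus $X$ is terminal, and the complement of the adjoint divisor on the resolution is the smooth locus of $X$. This locus differs from $X^\circ$ in codimension at least two, which changes neither the Picard group, nor the Brauer group, nor the Tamagawa volume. By (2), $\alpha\beta=n/m$. So the constant is the predicted one.

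By (1), a point $x\in X^\circ(F)$ has a representative over $F$ if and only if $\mathcal A(x)$ is split. Every set $X^\circ(\mathbb A)_A$ has positive volume, and a non-split admissible algebra exists if and only if $e>1$. Assertion ii) now follows from Theorem 1.6.2 ii). ∎

## 3. Appendix: Four quoted results

**Theorem 3.1** (Kempf [Ke]). *Let a connected reductive group over a perfect field act linearly, and let $u\ne0$ be a rational vector in the null cone. Then some rational cocharacter drives $u$ to $0$. Over the algebraic closure, there is a parabolic subgroup which contains the stabilizer of the line through $u$, and each of its maximal tori contains a cocharacter driving $u$ to $0$.*

**Theorem 3.2** (absolute Siegel lemma; [Zh], [RT]). *A Hermitian bundle of rank $n$ and degree zero over the ring of integers of any number field has a basis over $\bar{\mathbb Q}$ whose absolute logarithmic heights sum to at most $C_n$.*

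**Theorem 3.3** (Schanuel, Peyre, Ekedahl, Serre; see [Pe], [BBL], [BL]). *Fix a continuous adelic metric on the anticanonical bundle of $\mathbb P_F^{m-1}$. The counting measure on the rational points of height at most $B$, divided by $B$, converges weakly to $1/m$ times the Tamagawa measure. A thin set contributes $o(B)$ points. Given a closed subscheme of codimension at least two, the points which reduce into it at some place outside $S'$ have an upper density which tends to zero as $S'$ grows.*

**Theorem 3.4** (Weil [We], Chapter III). *Let $A$ be a central simple $F$-algebra of degree $k\le n$. The Tamagawa number of $A^\times/\mathbb G_m$ is $k$. The Tamagawa volumes of $A\backslash A_{\mathbb A}$ and $A^\times\backslash A_{\mathbb A}^{\times,1}$ depend only on $F$ and $k$.*

We use this in the following form. Give a maximal order, respectively its group of units, volume $1$ at all finite places. In comparison with the split algebra, this changes the measure at a ramified place by a factor of at most $q_v^{C_n}$. So both volumes become $\ll\prod q_v^{C_n}$, the product running over the ramified finite places.
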